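\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[parfill]{parskip}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\sg}{\mathsf g}
\newcommand{\be}{\mathbf e}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ri}{\mathrm i}
\newcommand{\msc}{m_{\rm sc}}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Edge Universality of Sparse Random Matrices\\ Down to the Critical Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

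\begin{document}
\maketitle

\begin{abstract}
We study the extreme eigenvalues of sparse random matrices, including the adjacency matrix of the Erd\H{o}s--R\'enyi graph $G(N,p)$. Huang and Yau showed that they have Tracy--Widom fluctuations, up to a random shift, when $Np\ge N^\varepsilon$. We prove:
(i) Edge universality holds whenever $Np\ge b\log N$ with $b>b_*=1/(\log4-1)$. It is known to fail for $b<b_*$.
(ii) The shift is the spectral radius of the universal covering tree, and the two edges are asymptotically independent.
In particular, for $b\log N\le Np\ll N^{1/3}$, the graph is Ramanujan with limiting probability approximately $0.69$.
\end{abstract}

\section{Introduction}

This paper concerns the largest and smallest eigenvalues of sparse random matrices. The model case is the adjacency matrix of the Erd\H{o}s--R\'enyi graph $G(N,p)$, with degree parameter $d=Np$. After centering and normalization, its eigenvalue distribution tends to the semicircle law on $[-2,2]$ as soon as $d\to\infty$.

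The behavior of the extreme eigenvalues changes at $d=b_*\log N$, where
\[
b_*=\frac1{\log 4-1}\approx2.59 .
\]
Above this threshold they converge to $\pm2$. Below it, vertices of degree larger than $2d$ create outliers \cite{ADK1,TY}, which have Poisson statistics \cite{ADK4}.

The fluctuations above the threshold have been identified when $d$ is at least a power of $N$. The Tracy--Widom law was obtained for $d\gg N^{2/3}$ in \cite{EKYY} and for $d\gg N^{1/3}$ in \cite{LS}; see \cite{BSX} for rates. For smaller $d$ the edge itself fluctuates on a scale larger than $N^{-2/3}$ \cite{HLY,HK}. For $d\ge N^\varepsilon$, Lee \cite{Lee} constructed a random edge around which the extreme eigenvalues are rigid, and Huang and Yau \cite{HY} proved that the remaining fluctuation is Tracy--Widom. An isotropic law in the same range is in \cite{HHW}. Henheik and Knowles \cite{HeK} recently proved bulk universality for $d\ge(\log N)^{2+\varepsilon}$. They state edge universality below $N^\varepsilon$ as an expectation \cite[Remark 1.6]{HeK}. To our knowledge it has been open for every $d=N^{o(1)}$.

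We prove edge universality for all $d\ge b\log N$ with $b>b_*$, and we identify the random edge as the spectral radius of the universal cover.

The edge in \cite{Lee,HY} is built from an expansion in powers of $d^{-1/2}$ up to a fixed order. For $d=N^{o(1)}$ no fixed order reaches the precision $N^{-2/3}$, and a gain of $d^{-1/2}$ no longer compensates a loss of $N^\varepsilon$. Our proof has three steps.
i) We replace the expansion by the exact solution of the recursion for the Green's function of the universal cover. Such equations go back to Aomoto \cite{Ao}; see also \cite{GK}. In a suitable parameter the solution is analytic across the edge.
ii) We prove a recursive moment estimate, in the spirit of \cite{LS,HLY,Lee,HY}, which loses only constant factors. Instead of expanding the error terms, we show that adding a vertex maps a class of them into itself and contracts by $O(d^{-1/2})$.
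iii) The same computation gives the microscopic loop equations. By a theorem of Bourgade and Huang \cite{BH}, these determine the limit.

Random regular graphs provide a useful comparison. For fixed degree, Huang, McKenzie and Yau \cite{HMY} proved edge universality using Green's functions of trees, and deduced that about $69\%$ of these graphs are Ramanujan. There the covering tree is deterministic. An irregular graph is called Ramanujan if its nontrivial eigenvalues are bounded in modulus by the spectral radius of its own universal cover \cite{Gr}. Random lifts of a fixed graph satisfy this bound up to $o(1)$ \cite{BC}. We obtain the same $69\%$ for Erd\H{o}s--R\'enyi graphs.

\noindent\textbf{Organization.} The rest of this section contains the model and the results. Section \ref{s:local} proves a rough local law, and Section \ref{s:edge} constructs the random edge. Section \ref{s:rig} proves the moment estimate and edge rigidity. Section \ref{s:loop} derives the loop equations, and Section \ref{s:graph} treats adjacency matrices.

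\noindent\textbf{Notations.} We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le CY$, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. The symbol $o(1)$ denotes a quantity bounded by a deterministic null sequence, uniformly in indices and spectral parameters. An event holds with overwhelming probability (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$. We write $X\prec Y$ or $X=O_\prec(Y)$ if $|X|\le N^{\fc}Y$ w.o.p.\ for every $\fc>0$. The Euclidean and operator norms are $\|\cdot\|$, and $\|\cdot\|_r$ is the $L^r$ norm of a random variable.

\subsection{Sparse random matrices}

\begin{definition}\label{d:H}
Let $H=(h_{ij})$ be a real symmetric $N\times N$ matrix whose entries on and above the diagonal are independent and centered. The off-diagonal entries have a common law with variance $1/N$. The diagonal entries have a common law with variance $O(1/N)$. We assume that, for a fixed $b>b_*$,
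\[
|h_{ij}|\le 1/q,\qquad q^2\ge b\log N .
\]
\end{definition}

If $A$ is the adjacency matrix of $G(N,p)$ and $b\log N\le d\le N/2$, then
\begin{equation}\label{e:ER}
H=\frac{A-\E A}{\sqrt{d(1-p)}}
\end{equation}
satisfies Definition \ref{d:H} with $q^2=d$.

\begin{definition}
Let $\mathbb T$ be the universal covering tree of the complete graph on $\{1,\dots,N\}$. Give each edge of $\mathbb T$ that covers $\{i,j\}$ the weight $|h_{ij}|$. We denote by $\rho(H)$ the norm of the weighted adjacency operator on $\ell^2(\mathbb T)$.
\end{definition}

For the adjacency matrix $A$ of a connected graph, $\rho(A)$ is the spectral radius of the universal cover of that graph.

\subsection{Main Results}

Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy$_1$ point process, the limit of the top GOE eigenvalues after centering at $2$ and multiplying by $N^{2/3}$. The distribution function $F_1$ of $\mathfrak a_1$ is the Tracy--Widom law.

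\begin{theorem}\label{t:main}
Let $H$ be as in Definition \ref{d:H}, with eigenvalues $\lambda_1\ge\dots\ge\lambda_N$. For every fixed $k$, the vectors
\[
\big(N^{2/3}(\lambda_i-\rho(H))\big)_{i\le k},\qquad \big(N^{2/3}(-\lambda_{N+1-i}-\rho(H))\big)_{i\le k}
\]
converge jointly in distribution to two independent copies of $(\mathfrak a_i)_{i\le k}$.
\end{theorem}

\begin{theorem}\label{t:graph}
Fix $b>b_*$ and let $b\log N\le d\le N/2$. Let $\mu_1\ge\dots\ge\mu_N$ be the eigenvalues of the adjacency matrix $A$ of $G(N,p)$, and let $H$ be given by \eqref{e:ER}.
\begin{enumerate}
\item[(i)] Theorem \ref{t:main} holds with $\lambda_i$ and $\lambda_{N+1-i}$ replaced by $(\mu_{i+1}+p)/\sqrt{d(1-p)}$ and $(\mu_{N+1-i}+p)/\sqrt{d(1-p)}$.
\item[(ii)] If $d=o(N^{1/3})$, then
\[
\Big(\frac{N^{2/3}}{\sqrt d}(\mu_{i+1}-\rho(A))\Big)_{i\le k},\qquad \Big(\frac{N^{2/3}}{\sqrt d}(-\mu_{N+1-i}-\rho(A))\Big)_{i\le k}
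\]
converge jointly to two independent copies of $(\mathfrak a_i)_{i\le k}$. In particular,
\[
\bP\big(\max(\mu_2,|\mu_N|)\le\rho(A)\big)\to F_1(0)^2\approx0.69 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The constant $b_*$ is optimal. For $d=b\log N$ with $b<b_*$, the top nontrivial eigenvalues have Poisson statistics \cite{ADK4}, so no shift produces the Airy process. We do not treat the window $d=(b_*+o(1))\log N$. Unlike \cite{HY}, we give no rate of convergence.
\end{remark}

\begin{remark}
Theorem \ref{t:main} also applies to the matrices of \cite{HY}, which satisfy $\E|h_{ij}|^k\le C_k/(Nq^{k-2})$ with $q\ge N^\varepsilon$. Indeed, truncating their entries at $N^{-\varepsilon/2}$, recentering and rescaling changes each entry by $O(N^{-10})$ w.o.p. The eigenvalues and $\rho$ then change by $O(N^{-9})$.
\end{remark}

\section{Local Law}\label{s:local}

Put $s_{ij}=h_{ij}^2\mathbf 1_{i\ne j}$, $\alpha_i=\sum_js_{ij}$ and $\mathring S=(s_{ij}-1/N)_{i,j}$. Let
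\[
G(z)=(H-z)^{-1},\qquad m(z)=\frac1N\Tr G(z),
\]
and let $\msc$ be the Stieltjes transform of the semicircle law. We often use the Ward identity $\sum_k|G_{jk}|^2=\Im G_{jj}/\Im z$.

Let $\hat H$ be $H$ with the last row and column removed. A hat on any object means that it is built from $\hat H$, with normalizing factors $1/N$ unchanged. For $j<N$ we write $h_j=h_{Nj}$, $s_j=h_j^2$ and $\sigma_j=s_j-1/N$, and we set $h=(h_j)$. The symbols $\E_h$ and $\bP_h$ refer to integration over the last row with its original law, for fixed $\hat H$.

\subsection{Removing large degrees}

Bennett's inequality gives $\bP(|\sum_j\sigma_j|\ge t)\le2\exp(-q^2((1+t)\log(1+t)-t))$. At $t=1$ the exponent is $-q^2/b_*$. Hence there is a small fixed $\varepsilon>0$ such that, for large $N$,
\begin{equation}\label{e:deg}
\bP(|\alpha_i-1|>1-4\varepsilon)\le N^{-1-\varepsilon}.
\end{equation}
This probability is too large to ignore in high moments, so we change the measure:
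\[
d\bQ=\frac{\chi\,d\bP}{\int\chi\,d\bP},\qquad \chi=\exp\Big(-(\log N)^2\sum_i(\alpha_i-2+2\varepsilon)_+\Big).
\]
The measure $\bQ$ is invariant under permutations of the indices and under $H\to-H$ applied together with the same change in $\bP$. By \eqref{e:deg}, $\chi=1$ with probability $1-o(1)$. Thus $d\bQ/d\bP\le2$, and the total variation distance between $\bP$ and $\bQ$ tends to zero. It suffices to prove our theorems under $\bQ$. \emph{From now on $\E$, ``w.o.p.''\ and $\prec$ refer to $\bQ$ unless stated otherwise.}

\begin{lemma}\label{l:Q}
(i) W.o.p., $\max_i\alpha_i\le2-\varepsilon$ and $\|\mathring S\|\lesssim q^{-1/2}$. There is a constant $K\ge3$ such that $\|H\|\le K$ with probability $1-o(1)$.

(ii) We have $\E[\,\cdot\,|\hat H]=\E_h[\nu\,\cdot\,]$, where $0\le\nu\le2$ for $\hat H$ in an event of overwhelming probability, and $\E_h|\nu-1|\prec1/N$.
\end{lemma}

\begin{proof}
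If some $\alpha_i>2-\varepsilon$, then $\chi\le e^{-\varepsilon(\log N)^2}$. For the norms we use \cite[Corollary 3.12 and Remark 3.13]{BvH}: a symmetric matrix $X$ with independent centered entries, $|X_{ij}|\le a$ and $\max_i\sum_j\operatorname{Var}X_{ij}\le v^2$, satisfies
\[
\bP(\|X\|\ge Cv+t)\le Ne^{-t^2/(Ca^2)} .
\]
Apply this to the off-diagonal part of $\mathring S$ with $a=q^{-2}$, $v=q^{-1}$, $t=q^{-1/2}$, and to $H$ with $t$ a large constant.

For (ii), $\nu=(\chi/\hat\chi)/\E_h[\chi/\hat\chi]$ and
\[
0\le1-\chi/\hat\chi\le\mathbf 1(\alpha_N>2-2\varepsilon)+(\log N)^2\sum_js_j\mathbf 1(\hat\alpha_j>2-3\varepsilon).
\]
So it suffices to show $\#\{j:\alpha_j>2-3\varepsilon\}\prec1$. Fix $k$. If $k$ given rows have $\alpha_j>2-3\varepsilon$, their sums over the other $N-k$ columns exceed $2-4\varepsilon$. These sums are independent under $\bP$. By \eqref{e:deg}, $k$ such rows exist with probability at most $N^{-\varepsilon k}$.
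\end{proof}

By (ii), an event that holds w.o.p.\ fails with $\bP_h$-probability $O_\prec(1/N)$. Also, for any $X$,
\begin{equation}\label{e:nu}
|\E_h[(\nu-1)X]|\prec N^{-1/2}(\E_h|X|^2)^{1/2}.
\end{equation}

\subsection{Local law for sparse random matrices}

\begin{lemma}\label{l:lde}
Let $a_j$ and $a_{jk}=a_{kj}$ be deterministic and bounded. The following hold with overwhelming $\bP_h$-probability.

(i) If $\frac1N\sum_j|a_j|=o(1)$, then $\sum_js_j|a_j|=o(1)$.

(ii) If $\max_j\frac1N\sum_k|a_{jk}|^2\lesssim N^{-\fc}$, then $\sum_ka_{jk}h_k=o(1)$ and $\sum_{j\ne k}h_ja_{jk}h_k=o(1)$.
\end{lemma}

\begin{proof}
(i) Say $|a_j|\le1$, and choose $t\to\infty$ with $e^t\frac1N\sum|a_j|\le1$. Then $\E_h\exp(tq^2\sum s_j|a_j|)\le e^{q^2}$. So the sum exceeds $t^{-1/2}$ with probability at most $e^{-q^2(\sqrt t-1)}$.

(ii) By \cite[Propositions 3.1 and 3.5]{HKM}, for even $r$ both sums have $L^r$ norm at most
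\[
C\Big(1+\frac r{1+(\log(\psi/\gamma))_+}\Big)^2\max(\gamma,\psi),
\]
provided $\gamma^2\ge\max_j\frac1N\sum_k|a_{jk}|^2$ and $\psi\ge\max|a_{jk}|/q$. Take $\gamma=CN^{-\fc/2}$ and $\psi=C(q^{-1}+N^{-\fc/4})$. Let $r/\log N\to\infty$ slowly and use Markov's inequality.
\end{proof}

Laws of the next type are due to Alt, Ducatez and Knowles \cite{ADK2,ADK3}. We include a proof for our model.

\begin{proposition}\label{p:weak}
Fix $\fc>0$. W.o.p., uniformly for $1\le\Re z\le K+3$ and $N^{-1+\fc}\le\Im z\le1$,
\begin{equation}\label{e:weak}
G_{jk}=\frac{-\delta_{jk}}{z+\alpha_j\msc}+o(1),\qquad \hat G_{jk}=G_{jk}+o(1),\qquad m=\msc+o(1),
\end{equation}
and $|G_{jj}|\asymp1$. If moreover $3/2\le\Re z\le K+2$, then
\begin{equation}\label{e:deloc}
\Im z\lesssim\Im m,\qquad \Im G_{jj}\prec\Im m,\qquad \Im\hat G_{jj}\prec\Im\hat m .
\end{equation}
\end{proposition}

\begin{proof}
We have $z+\alpha\msc=-(1-(\alpha-1)\msc^2)/\msc$. For $0\le\alpha\le2-\varepsilon$ this vanishes only at $\alpha=z=0$. So its inverse is bounded by a constant $C_0$ on our domain.

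Let $G^{(i)}$ be the Green's function with row and column $i$ removed. Suppose that at $z$ all entries of $G$ and of every $G^{(i)}$ are bounded by $C_0+2$. This is true when $\Im z=1$. The Ward identity, Lemma \ref{l:lde}(ii) and the Schur complement formulas give
\[
G_{jk}=o(1)\ \ (j\ne k),\qquad G^{(i)}_{jk}=G_{jk}+o(1),\qquad -\frac1{G_{ii}}=z+\sum_js_{ij}G^{(i)}_{jj}+o(1).
\]
The last sum equals $m+\sum_j\mathring S_{ij}G_{jj}+o(1)$. As $\|\mathring S\|=o(1)$, we get $\frac1N\sum_i|1+(z+m)G_{ii}|=o(1)$. Hence $1+zm+m^2=o(1)$, and $m$ is within $o(1)$ of $\msc$ or $1/\msc$. At $\Im z=1$ the first alternative holds because $\Im m>0$. The distance $|z^2-4|^{1/2}$ between the roots decreases with $\Im z$, so by continuity $m=\msc+o(1)$ as long as the assumed bound persists.

It follows that $\frac1N\sum_j|G^{(i)}_{jj}-\msc|=o(1)$. By Lemma \ref{l:lde}(i), $\sum_js_{ij}G^{(i)}_{jj}=\alpha_i\msc+o(1)$. This gives \eqref{e:weak} at $z$ and improves the assumed bound to $C_0+o(1)$. Decreasing $\Im z$ along a net of mesh $N^{-10}$, with a union bound, proves \eqref{e:weak}.

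The first bound in \eqref{e:deloc} follows from $\frac1N\Tr H^2\le3$. Since $\fc$ is arbitrary, \eqref{e:weak} shows that normalized eigenvectors of $H$ and $\hat H$ with eigenvalue in $[1,K+3]$ have entries $O_\prec(N^{-1/2})$. The other eigenvalues contribute $O(\Im z)$ to $\Im G_{jj}$ and $\Im\hat G_{jj}$.
\end{proof}

\section{The Random Edge}\label{s:edge}

\subsection{Equations on the universal cover}

Let $\Theta$ and $\Theta'$ be the complex neighborhoods of $[1,K+2]$ of radii $\varepsilon/10$ and $\varepsilon/20$. For $\theta\in\Theta$ and $0\le\alpha\le2-\varepsilon$,
\begin{equation}\label{e:range}
\varepsilon/2\le\Re\big(\theta-(\alpha-1)/\theta\big)\le\big|\theta-(\alpha-1)/\theta\big|\le K+4 .
\end{equation}
Fix a smooth compactly supported $\Pi:\mathbb C\to\mathbb C$ that commutes with conjugation and equals $-1/x$ for $\varepsilon/4\le|x|\le K+5$. Let $M=\sup|\Pi|$. Consider the system
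\begin{equation}\label{e:sys}
x_j=\theta+\sum_{k\ne j}s_{jk}\gamma_{kj}-\frac1N\sum_kg_k,\qquad g_j=\Pi(x_j),\qquad \gamma_{ji}=\Pi(x_j-s_{ij}\gamma_{ij})\quad(i\ne j).
\end{equation}
Define
\[
E(\theta)=\theta-\frac1N\sum_jg_j(\theta),\qquad \xi(\theta)=\sum_{j<N}\sigma_j\hat g_j(\theta),\qquad \tau=\sup_{\theta\in\Theta}|g_N(\theta)-\Pi(\theta+\xi(\theta))| .
\]
We also put $\beta=|\alpha_N-1|+\beta_N$. Here $\beta_N\to0$ is deterministic, and tends to zero slowly enough to dominate $1/q$ and the $o(1)$ errors in Propositions \ref{p:weak} and \ref{p:tree}(i).

\begin{proposition}\label{p:tree}
W.o.p., the system \eqref{e:sys} and its version for $\hat H$ have unique solutions for all $\theta\in\Theta$. They are holomorphic in $\theta$ and real for real $\theta$. Uniformly in $\theta$:
\begin{enumerate}
\item[(i)] $x_j=\theta-(\alpha_j-1)/\theta+o(1)$ and $E(\theta)=\theta+1/\theta+o(1)$. The same holds with hats, and $\theta+\xi=x_N+o(1)$.
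\item[(ii)] $\sum_{j<N}|g_j-\hat g_j|\prec1$ and $\E[\tau|\hat H]\prec1/N$.
\item[(iii)] $N(E(\theta)-\hat E(\theta))=1/\theta+O(\beta)$ on $\Theta'$.
\end{enumerate}
\end{proposition}

We prove this in Section \ref{s:ptree}. By (i) and Rouch\'e's theorem, $E$ has a unique critical point $\theta_*$ in $\Theta'$. It is real and equals $1+o(1)$. The \emph{random edge} is
\[
\cL=E(\theta_*)=2+o(1).
\]
By (iii) and Cauchy's estimates,
\begin{equation}\label{e:dL}
|\theta_*-\hat\theta_*|\lesssim1/N,\qquad \cL-\hat\cL=1/N+O(\beta/N).
\end{equation}
On $\Theta'$ we have $E(\theta)-\cL=(\theta-\theta_*)^2(1/\theta+o(1))$. Hence $E-\cL=\zeta^2$ for a holomorphic $\zeta=\theta^{1/2}-\theta^{-1/2}+o(1)$ that is real on the real axis. Since $\Re\zeta'\asymp1$,
\begin{equation}\label{e:zeta}
|\zeta(\theta)|\asymp|\theta-\theta_*|,\qquad \Im\zeta(\theta)\asymp\Im\theta\quad(\Im\theta>0),\qquad |E'(\theta)|\lesssim|\theta-\theta_*| .
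\end{equation}

Where the construction fails, or $\theta\notin\Theta$, we assign fixed bounded values to these objects. For hatted objects we do the same according to $\hat H$ alone. All variables below are then bounded by powers of $N$, so exceptional events can be ignored in expectations. Pointwise estimates below are meant w.o.p.

\begin{proposition}\label{p:rho}
With probability $1-o(1)$, $\cL=\rho(H)$.
\end{proposition}

\begin{proof}
We first note that if positive numbers $y_{ji}$ satisfy
\begin{equation}\label{e:schur}
\frac1{y_{ji}}+\sum_{k\ne i,j}s_{jk}y_{kj}\le\lambda\qquad\text{for all }i\ne j,
\end{equation}
then $\rho(H)\le\lambda$. Indeed, take a finitely supported $f\ge0$ on $\mathbb T$, and root $\mathbb T$ outside its support. For a vertex $c$ covering $j$ whose parent $a$ covers $i$, write $y_c=y_{ji}$. Sum the inequalities
\begin{equation}\label{e:amgm}
2|h_{ij}|f(a)f(c)\le s_{ij}y_cf(a)^2+f(c)^2/y_c
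\end{equation}
over all edges. This bounds the quadratic form at $f$ by $\lambda\|f\|^2$.

By Proposition \ref{p:tree}(i) and \eqref{e:range}, the system \eqref{e:sys} reads $-1/\gamma_{ji}=E(\theta)+\sum_{k\ne i,j}s_{jk}\gamma_{kj}$. So $y_{ji}=-\gamma_{ji}(\theta_*)>0$ satisfies \eqref{e:schur} with equality for $\lambda=\cL$. Hence $\rho(H)\le\cL$.

Let $\psi_{ji}=\gamma'_{ji}(\theta_*)/y_{ji}^2$. Since $E'(\theta_*)=0$, we have $\psi_{ji}=\sum_{k\ne i,j}s_{jk}y_{kj}^2\psi_{kj}$. By (i) and Cauchy's estimate, $\psi_{ji}=\alpha_j+o(1)$. By \eqref{e:deg}, all these numbers are positive with probability $1-o(1)$.

Take the subtree below a vertex $c_0$. Define $f(c_0)=1$ and $f(c)=|h_{ij}|y_cf(a)$, so that \eqref{e:amgm} is an equality. The sum of $\psi_cf(c)^2$ over a generation does not depend on the generation. So every generation has $\ell^2$ mass $\asymp1$. The restriction of $f$ to $R$ generations has squared norm $\asymp R$. Its quadratic form is $\cL$ times its squared norm, up to $O(1)$ from the first and last generations. Letting $R\to\infty$ gives $\rho(H)\ge\cL$.
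\end{proof}

\subsection{Proof of Proposition \ref{p:tree}}\label{s:ptree}

We work on the event of overwhelming probability in Lemma \ref{l:Q}(i).

\noindent\textit{Step 1 (contraction).}
Write $e_{ji}=\gamma_{ji}-g_j$ and $\|e\|_S^2=\sum s_{ij}|e_{ji}|^2$. Consider the map that computes $x$ from $(g,\gamma)$ by the first equation in \eqref{e:sys}, and then new values $(g^+,\gamma^+)$ by the other two. Its outputs are bounded by $M$. We have
\begin{equation}\label{e:xform}
x_j=\theta+(\mathring Sg)_j+\sum_ks_{jk}e_{kj}.
\end{equation}
For two inputs bounded by $M$, the differences therefore satisfy
\[
\|\Delta x\|\le\|\mathring S\|\|\Delta g\|+2\|\Delta e\|_S,\qquad \|\Delta g^+\|\lesssim\|\Delta x\|,\qquad |\Delta e^+_{ji}|\lesssim s_{ij}(|\Delta x_j|+|\Delta\gamma_{ij}|).
\]
As $s_{ij}\le q^{-2}$, the map contracts $\|\Delta g\|+q\|\Delta e\|_S$ by a factor $O(q^{-1/2})$. The variables $\gamma_{ji}$ with $s_{ij}=0$ are determined by the others. So there is a unique solution, which is real for real $\theta$.

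The same bounds show that adding a vector $\phi$ to the equation for $x$ moves $x$ and $g$ by $O(\|\phi\|)$ in norm. In particular the solution is $O(\sqrt N)$-Lipschitz in $\theta$. Restricted to indices below $N$, it solves the system for $\hat H$ with $\phi_j=s_j\gamma_{Nj}-g_N/N$. Hence
\begin{equation}\label{e:loo}
\sum_{j<N}\big(|x_j-\hat x_j|^2+|g_j-\hat g_j|^2\big)\lesssim q^{-2}.
\end{equation}

\noindent\textit{Step 2 (the cutoff is inactive).}
By \eqref{e:xform} and $|e_{kj}|\lesssim q^{-2}$, we have $\frac1N\sum|x_j-\theta|^2\lesssim1/q$. Thus $\frac1N\sum|g_j+1/\theta|=o(1)$, and likewise for $\hat g$. This gives the claim on $E$ and $\hat E$.

By \eqref{e:loo}, $|\gamma_{jN}-\hat g_j|\lesssim1/q$, so $x_N=\theta+\xi+O(1/q)$. Lemma \ref{l:lde}(i), applied on a net of values of $\theta$, gives
\begin{equation}\label{e:xi}
\xi(\theta)=-(\alpha_N-1)/\theta+o(1).
\end{equation}
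Symmetry in the indices and \eqref{e:loo} now prove (i). By \eqref{e:range}, all arguments of $\Pi$ lie inside the region where $\Pi(x)=-1/x$. The holomorphic implicit function theorem shows that the solution is holomorphic.

\noindent\textit{Step 3 (short cycles).}
Iterate both systems from zero. After $n=\lceil60\log N/\log q\rceil$ steps, all variables are within $N^{-10}$ of their limits. Note that $C^n=N^{o(1)}$ for every constant $C$.

Let $D^t_j$ and $D^t_{ji}$ be the moduli of the differences between the two iterates of $g_j$ and of $\gamma_{ji}$ at step $t$, with the convention $\hat\gamma_{jN}=\hat g_j$. With $\mu^t=\frac1N(1+\sum_jD_j^t)$,
\[
D^{t+1}_{ji}\lesssim\sum_{k\ne i,j,N}s_{jk}D^t_{kj}+s_j\mathbf 1_{i\ne N}+\mu^t .
\]
The same bound holds for $D_j^{t+1}$ without the restrictions involving $i$. Taking the maximum over $i$ and summing over $j$ gives $\mu^t\le C^{t+1}/N$. This proves the first claim of (ii).

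Let $B_{jk}$ be the sum of $\prod s$ over non-backtracking walks from $j$ to $k$ that avoid $N$ and have length between $1$ and $n$. Unrolling the recursion gives $D^n_{jN}\le C^n(1/N+\sum_kB_{jk}s_k)$. Since
\[
x_N-\theta-\xi=\sum_js_j(\gamma_{jN}-\hat g_j)+O_\prec(1/N),
\]
we get $\tau\prec1/N+\sum_{j,k}s_jB_{jk}s_k$. The $\E_h$-expectation of the last sum is at most $N^{-2}\sum B_{jk}+N^{-1}\sum B_{jj}$. As $\sum_kB_{jk}\le2^{n+1}$, it remains to show $\sum_jB_{jj}\prec1$.

Cut a closed non-backtracking walk at its first self-intersection. It becomes a path, a cycle of length at least $3$, and a remaining walk. Summing out the first and last parts gives $\sum_jB_{jj}\le C^n\sum_{\ell=3}^n\mathcal C_\ell$, where $\mathcal C_\ell=\sum s_{i_1i_2}\cdots s_{i_\ell i_1}$ over distinct indices.

Fix $k$. Under $\bP$, condition on the entries along at most $k$ given cycles of length $\ell$. The conditional expectation of $\mathcal C_\ell$ is at most $\Tr\mathsf A^\ell$, where $\mathsf A$ has entries $q^{-2}$ on those cycles and $1/N$ elsewhere. For large $N$,
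\[
\|\mathsf A\|\le1+2kq^{-2}\le2,\qquad \Tr\mathsf A^2\le1+2knq^{-4}\le2,
\]
so $\Tr\mathsf A^\ell\le2^\ell$. By induction, the $k$-th moment of $\mathcal C_\ell$ under $\bP$ is at most $2^{\ell k}$. Thus $\mathcal C_\ell\prec1$, which proves (ii).

\noindent\textit{Step 4 (change of $E$).}
Let $t=s_{ij}\gamma_{ij}\gamma_{ji}$. Then $g_j=\gamma_{ji}/(1-t)$, and so
\[
s_{ij}g_j\gamma_{ij}=\frac t{1-t}=\varphi(s_{ij}g_ig_j),\qquad \varphi(u)=\frac{\sqrt{1+4u}-1}2=u+O(u^2).
\]
The identity $1+g_jx_j=0$ becomes
\[
R_j(g):=1+\theta g_j+\sum_k\Big(\varphi(s_{jk}g_jg_k)-\frac{g_jg_k}N\Big)=0 .
\]
Hence $\hat R_j(\hat g)=0$ and $\hat R_j(g)=-\sigma_jg_jg_N+O(s_j^2)$ for $j<N$.

The matrix $\mathcal J_{jk}=\hat g_k\,\partial_k\hat R_j(\hat g)$ is symmetric. Differentiation in $\theta$ gives $\mathcal J(\hat g'/\hat g)=-\hat g$, with entrywise division. By Taylor's formula and \eqref{e:loo}, $\hat R(g)=\mathcal J((g-\hat g)/\hat g)$ up to an error with $\ell^1$ norm $O(q^{-2})$. Pair this with $\hat g'/\hat g$, whose entries are bounded on $\Theta'$. Using \eqref{e:loo} again, we obtain
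\[
\sum_{j<N}(g_j-\hat g_j)=g_N\xi'+O(q^{-2}).
\]
So $N(E-\hat E)=-g_N(1+\xi')+O(q^{-2})$. Now (iii) follows from (i) and \eqref{e:xi}. \qed

\section{Edge Rigidity}\label{s:rig}

\subsection{Self-consistent equation}

Fix a small $\delta>0$ and let
\[
z=\cL+w,\qquad w\in\mathcal D=\{\kappa+\ri\eta:-\delta\le\kappa\le K-1,\ N^{-3/4}\le\eta\le\delta\},\qquad \theta=z+m(z).
\]
By \eqref{e:weak}, $\theta=-1/\msc(z)+o(1)$. For $\delta$ small, this lies in $\Theta'$ at a fixed positive distance from its boundary. We abbreviate $G=G(z)$, $m=m(z)$, $g_j=g_j(\theta)$, and define
\[
v_j=G_{jj}-g_j,\qquad P=\frac1N\sum_jv_j=E(\theta)-z .
\]
The function $P$ takes the place of the random polynomial in \cite{Lee,HY}. Our control parameters are
\[
\Psi^2=\frac{\Im m}{N\eta}+N^{-2/3},\qquad \Lambda=|\theta-\theta_*|+\Psi .
\]
Note that $\Psi\lesssim N^{-1/8}$.

\begin{proposition}\label{p:mom}
For every fixed integer $r\ge1$, uniformly in $w\in\mathcal D$,
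\[
\E|P|^{2r}\lesssim\E(\Lambda\Psi^3)^r .
\]
\end{proposition}

Before proving this, we derive the rigidity estimates from it. Put $m_*=\theta_*-\cL$ and
\[
Y(w)=N^{1/3}\big(m(\cL+N^{-2/3}w)-m_*\big)=\sum_i\frac1{N^{2/3}(\lambda_i-\cL)-w}-N^{1/3}m_* .
\]

\begin{proposition}\label{p:rig}
(i) For every $r$, $\E|Y(w)|^r\lesssim1$, uniformly on compact subsets of $\mathbb C\setminus\mathbb R$.

(ii) $\lim_{t\to\infty}\limsup_{N\to\infty}\bQ(N^{2/3}(\lambda_1-\cL)>t)=0$.
\end{proposition}

\begin{proof}
Take $z=\cL+N^{-2/3}w$ with $\Im w\asymp1$. Let $u=N^{1/3}\zeta(\theta)$ and $\mathsf P=N^{2/3}P$, so that $u^2=w+\mathsf P$. By \eqref{e:zeta},
\[
N^{1/3}\Im m\lesssim\Im u,\qquad N^{2/3}\Psi^2\lesssim1+\Im u,\qquad N^{1/3}\Lambda+|Y(w)|\lesssim1+|u|+N^{-1/3}|w| .
\]
For the values of $w$ used below, $N^{-1/3}|w|\lesssim|w|^{1/2}$, and the bound $N^{1/3}\Lambda\lesssim1+|u|$ holds without that term. Proposition \ref{p:mom} thus gives
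\begin{equation}\label{e:boot}
\|\mathsf P\|_{2r}\lesssim\big\|(1+|u|)^{1/2}(1+\Im u)^{3/4}\big\|_{2r}.
\end{equation}
For bounded $w$ the right side is $O(1+\|\mathsf P\|_{2r}^{5/8})$. This proves (i).

Now let $w=\kappa+\ri$ with $1\le\kappa\le(K-1)N^{2/3}$. From $u^2=\kappa+\ri+\mathsf P$ we get
\[
|u|\lesssim\kappa^{1/2}+|\mathsf P|^{1/2},\qquad \Im u\lesssim(1+|\mathsf P|)\kappa^{-1/2}.
\]
Treating $|\mathsf P|\le\kappa$ and $|\mathsf P|>\kappa$ separately, the variable on the right of \eqref{e:boot} is $O(\kappa^{1/4}+|\mathsf P|^{3/4})$. Hence $\|\mathsf P\|_{2r}\lesssim\kappa^{1/4}$ and $\|N^{1/3}\Im m\|_{2r}\lesssim\kappa^{-1/4}$.

An eigenvalue within $N^{-2/3}$ of $\Re z$ forces $N^{1/3}\Im m\ge1/2$. With $r=4$, this has probability $O(\kappa^{-2})$. Sum over integers $\kappa\ge t-1$, and use that $\|H\|\le K$ with probability $1-o(1)$.
\end{proof}

\subsection{Adding one vertex}

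Set $\hat z=\hat\cL+1/N+w$. By \eqref{e:dL}, $|z-\hat z|\lesssim\beta/N$. Hatted quantities are evaluated at $\hat z$ and $\hat\theta=\hat z+\hat m(\hat z)$, so they depend only on $\hat H$. Write $G^\circ=G(\hat z)$ and
\begin{gather*}
\sg=\Pi(\hat\theta+\xi(\hat\theta)),\qquad U=\sum_j\sigma_j\hat v_j,\qquad Z=\sum_{j\ne k}h_j\hat G_{jk}h_k-h_{NN},\qquad X=U+Z,\\
\hat V^2=\frac1N\sum_j|\hat v_j|^2,\qquad \omega=1+\frac{\Im G_{NN}}{\Im m}.
\end{gather*}
By \eqref{e:deloc}, $\omega\prec1$.

Since $|z-\hat z|\ll\eta$, we have $\Im G^\circ_{jj}\asymp\Im G_{jj}$. The resolvent and Ward identities give
\begin{equation}\label{e:shift}
|G_{jk}-G^\circ_{jk}|\lesssim\frac{\beta}{N\eta}(\Im G_{jj}\Im G_{kk})^{1/2},\qquad \frac1N\sum_k\big(|G_{Nk}|^2+|G^\circ_{Nk}|^2\big)\lesssim\omega\frac{\Im m}{N\eta}.
\end{equation}
Combining this with $G^\circ_{jk}-\hat G_{jk}=G^\circ_{jN}G^\circ_{Nk}/G^\circ_{NN}$, we get
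\begin{equation}\label{e:dG}
|m-\hat m|+\frac1N\sum_{j<N}|G_{jj}-\hat G_{jj}|+\frac1{N^2}\sum_{j,k<N}|G_{jk}-\hat G_{jk}|\lesssim\omega\frac{\Im m}{N\eta}.
\end{equation}
Proposition \ref{p:tree}(ii) and the bound $|g_j'|\lesssim1$ then give
\begin{equation}\label{e:dg}
|\theta-\hat\theta|+\frac1N\sum_{j<N}|g_j-\hat g_j|\lesssim\omega\Psi^2,\qquad |g_N-\sg|\lesssim\omega\Psi^2+\tau .
\end{equation}

The Schur complement formula reads $-1/G^\circ_{NN}=\hat\theta+\xi(\hat\theta)+X=-1/\sg+X$. By Propositions \ref{p:weak} and \ref{p:tree}(i), $X=o(1)$. Thus
\begin{equation}\label{e:v}
G^\circ_{NN}=\sg+\sg G^\circ_{NN}X,\qquad v_N=\sg^2X+O(|X|^2+\omega\Psi^2+\tau).
\end{equation}

\begin{definition}
A positive function $W$ of $H$ is \emph{tame} if it is permutation invariant, lies between two fixed powers of $N$, and satisfies $W\asymp\hat W$ w.o.p.\ for some function $\hat W$ of $\hat H$. For tame $a$, we write $X=O_2(a)$ if $\E[|X|^2W]\lesssim\E[a^2W]$ for every tame $W$. We write $X=o_2(a)$ if this holds with an additional factor $o(1)$.
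\end{definition}

Sums, products and powers of tame variables are tame. By \eqref{e:dG} and \eqref{e:dg}, $\Im m$, $\Psi$ and $\Lambda$ are tame. If $X=O_2(a)$ and $X'=O_2(a')$, then Cauchy--Schwarz with the weights $Wa'/a$ and $Wa/a'$ gives
\[
\E[|XX'|W]\lesssim\E[aa'W].
\]
There is an extra factor $o(1)$ if either bound is $o_2$. We use this rule without comment.

\begin{lemma}\label{l:two}
We have $\omega=O_2(1)$ and $\beta=o_2(1)$. The variables $Z$, $\hat V$, $v_N$ are $O_2(\Psi)$. The variables $U$, $\beta Z$, $\tau^{1/2}$ are $o_2(\Psi)$.
\end{lemma}

\begin{proof}
To bound a weighted expectation we replace $W$ by $\hat W$, use $\nu\le2$, and integrate over $h$. The claims on $\beta$, $Z$ and $\tau$ then follow from $\E_h(\alpha_N-1)^2\lesssim q^{-2}$, $\E_h|Z|^2\lesssim\hat\Psi^2$ and Proposition \ref{p:tree}(ii).

For $\beta Z$, expand $\E_h[(\sum_a\sigma_a)^2h_jh_kh_lh_n]$ with $j\ne k$ and $l\ne n$. It is $O(q^{-2}N^{-2})$ if $\{j,k\}=\{l,n\}$. It is $O(q^{-2}N^{-3})$ if the pairs share exactly one index, and it is zero otherwise. By Cauchy--Schwarz and the Ward identity, $\E_h[(\alpha_N-1)^2|Z|^2]\lesssim q^{-2}\hat\Psi^2$.

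Next, $\Im G^\circ_{NN}=|G^\circ_{NN}|^2(\eta+h^T(\Im\hat G)h)$. As $\Im\hat G$ is positive semidefinite,
\begin{equation}\label{e:quad}
\E_h\big(h^T(\Im\hat G)h\big)^2\le3(\Im\hat m)^2+\frac1{Nq^2}\sum_j(\Im\hat G_{jj})^2 .
\end{equation}
By \eqref{e:deloc} and \eqref{e:dG}, $\frac1N\sum_j(\Im\hat G_{jj}-\Im G_{jj})^2\prec(\Im m)^2/(N\eta)$. By permutation invariance, $\frac1N\sum_j(\Im G_{jj})^2$ may be replaced by $(\Im G_{NN})^2$ under the expectation. Therefore
\[
\E[\omega^2W]\lesssim\E W+q^{-2}\E[\omega^2W],
\]
and the last term can be absorbed.

Finally, $\E_h|U|^2\le q^{-2}\hat V^2$. By \eqref{e:dG} and \eqref{e:dg}, $\hat V^2\lesssim\frac1N\sum|v_j|^2+\omega\Psi^2$. Permutation invariance and \eqref{e:v} give
\[
\E[|v_N|^2W]\lesssim\E[\Psi^2W]+q^{-2}\E[|v_N|^2W].
\]
This proves the claims on $v_N$, $\hat V$ and $U$.
\end{proof}

\subsection{Proof of Proposition \ref{p:mom}}

The next proposition is the main estimate of the paper. In it, $\omega$ may be replaced by any larger variable that is $O_\prec(1)$ and $O_2(1)$.

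\begin{proposition}\label{p:key}
Let $W,W'$ be tame. Let $F$ be a permutation invariant function of $H$, and $\hat F$ a function of $\hat H$, both bounded by a power of $N$. Suppose that w.o.p.
\[
|F|+|\hat F|\lesssim W,\qquad |F-\hat F|\lesssim\omega W' .
\]
Then, with $\cE=\E[\Psi^2W+\Psi W']$,
\[
|\E[PF]|\lesssim\cE,\qquad \E[\sg^2X\hat F]=o(1)\,\cE .
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{p:mom}]
Let $\hat P=\hat E(\hat\theta)-\hat z$ and $\Xi=(\Lambda\Psi^3)^{1/2}$, so that $\Xi\ge\Psi^2$. By \eqref{e:zeta}, \eqref{e:dg} and Proposition \ref{p:tree}(iii),
\[
|P-\hat P|\lesssim\omega\Lambda\Psi^2+1/N\lesssim\omega\Lambda\Psi^2=o(1)\,\Xi .
\]
Here we used $\Psi^3\ge1/N$. So $|P|+\Xi$ is tame. Apply Proposition \ref{p:key} with
\[
F=P^{r-1}\bar P^r,\qquad W=(|P|+\Xi)^{2r-1},\qquad W'=\Lambda\Psi^2(|P|+\Xi)^{2r-2}.
\]
It gives $\E|P|^{2r}\lesssim\E[\Xi(|P|+\Xi)^{2r-1}]$. Young's inequality finishes the proof.
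\end{proof}

\subsection{Proof of Proposition \ref{p:key}}\label{s:key}

We may assume $W'\ge\Psi^2W$, since adding $\Psi^2W$ to $W'$ changes $\cE$ by a bounded factor. Fix one event of overwhelming probability on which the preceding pointwise estimates hold, and a large constant $C_1$.

Consider random functions $f$ of one or two variables, holomorphic for $|a_i|<2M$ and depending on $H$ in a permutation invariant way. Call $f$ \emph{admissible} if it comes with a holomorphic $\hat f$ depending only on $\hat H$, such that $|f|,|\hat f|\le N^{C_1}$ always, and on the fixed event
\[
|f|,|\hat f|\le W,\qquad |f-\hat f|\le\omega W' .
\]
A constant multiple of $F$ is admissible. Define the finite numbers
\[
\mathfrak P=\sup_f\Big|\E\frac1N\sum_jf(g_j)v_j\Big|,\qquad \mathfrak O=\sup_f\Big|\E\frac1{N^2}\sum_{j,k}f(g_j,g_k)G_{jk}\Big|,
\]
where the suprema are over admissible $f$. We will show that both are $O(\cE)$.

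\noindent\textit{Step 1 (integrate over the last row).}
Let $(h',\sigma')$, $(h'',\sigma'')$ and $(h'_j,\sigma'_j)_{j\le N}$ be independent copies of $(h_1,\sigma_1)$ under its original law, and let $\E'$ be the expectation over them. Put
\[
\sg'=\Pi\Big(\theta+\sum_j\sigma'_jg_j\Big),\qquad \sg'[u]=\frac{\sg'}{1-u\sg'} .
\]
Write $f_1(a)=a^2f(a)$ if $f$ has one variable, and $f_2(a_1,a_2)=a_1f(a_1,a_2)$ if it has two. Define
\begin{align*}
T_1f(a)&=N\E'\big[\sigma'f_1(\sg'[\sigma'a])\big],\\
T_2f(a_1,a_2)&=N^2\E'\big[h'h''f_1(\sg'[\sigma'a_1+\sigma''a_2])\big],\\
T_3f(a_1,a_2)&=N\E'\big[h'f_2(\sg'[\sigma'a_1],a_2)\big].
\end{align*}
Define $\widehat{T_if}$ in the same way from $\hat f$, $\hat\theta$ and $\hat g_j$.

We claim that \emph{each $T_if$ is $O(1/q)$ times an admissible function.} The prefactors $\sigma',h',h''$ are centered. So we may replace the integrand by its first difference in $\sigma'$, or for $T_2$ by its mixed difference in $\sigma',\sigma''$. The points $\sg'[\cdot]$ have modulus at most $3M/2$, so Cauchy's estimates apply. Moreover,
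\[
N\E'|\sigma'|^2+N\E'|h'\sigma'|\lesssim1/q .
\]
This gives the bounds on $T_if$ and $\widehat{T_if}$. By \eqref{e:dg}, putting hats changes $\sg'$ by $O(\omega\Psi^2)$ in $\E'$-mean. Hence $|T_if-\widehat{T_if}|\lesssim q^{-1}\omega(W'+\Psi^2W)$, which proves the claim.

Up to errors $O_\prec(W/N)$, for $j\ne k$ and $|a|\le M$ we have
\begin{equation}\label{e:T}
\begin{gathered}
N\E_h[\sigma_j\sg^2\hat f(\sg)]=\widehat{T_1f}(\hat g_j),\qquad N^2\E_h[h_jh_k\sg^2\hat f(\sg)]=\widehat{T_2f}(\hat g_j,\hat g_k),\\
N\E_h[h_j\sg\hat f(\sg,a)]=\widehat{T_3f}(\hat g_j,a).
\end{gathered}
\end{equation}
To see the first identity, let $\phi=\hat f_1\circ\Pi$, a smooth function whose derivatives are $O(W)$. Let $x=\hat\theta+\xi(\hat\theta)$ and $x^j=x-\sigma_j\hat g_j$. The left side is
\[
N\E_h\E'\big[\sigma'\big(\phi(x^j+\sigma'\hat g_j)-\phi(x^j)\big)\big].
\]
Replacing $x^j$ by $x$ costs $O(W\E_h|\sigma_j|)=O(W/N)$. By Proposition \ref{p:tree}(i) and Lemma \ref{l:Q}(ii), outside an event of $\bP_h$-probability $O_\prec(1/N)$ we have $\Pi(x+u)=\sg/(1-u\sg)$ for all $|u|\lesssim q^{-2}$. This gives the first identity. The third is proved identically. For the second, remove both indices $j,k$ from $x$ and use the mixed difference.

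\noindent\textit{Step 2 (off-diagonal sums).}
By permutation invariance, the expectation in $\mathfrak O$ equals $\E\frac1N\sum_kf(g_N,g_k)G_{Nk}$. The term $k=N$ is $O(W/N)$. By \eqref{e:shift} and \eqref{e:dg}, replacing $f(g_N,g_k)G_{Nk}$ by $\hat f(\sg,\hat g_k)G^\circ_{Nk}$ changes the average over $k<N$ by
\[
O\big(\omega^{3/2}\Psi W'+(\omega\Psi^2+\tau)W\big).
\]
By \eqref{e:v},
\[
G^\circ_{Nk}=-\sg\sum_jh_j\hat G_{jk}+\sg XG^\circ_{Nk},
\]
and the last term contributes $O(|X|\omega^{1/2}\Psi W)$. All these errors have expectation $O(\cE)$ by Lemma \ref{l:two}.

In the main term we drop $\nu$ by \eqref{e:nu}, at cost $O_\prec(N^{-1/2}\Psi W)$. Then \eqref{e:T} turns it into
\[
-\E\frac1{N^2}\sum_{j,k<N}\widehat{T_3f}(\hat g_j,\hat g_k)\hat G_{jk}+O(\cE).
\]
By \eqref{e:dG}, \eqref{e:dg} and the Ward identity, removing the hats and restoring the index $N$ costs $O(q^{-1}\omega(\Psi W'+\Psi^2W))$. Thus $\mathfrak O\lesssim\mathfrak O/q+\cE$, and so $\mathfrak O\lesssim\cE$.

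\noindent\textit{Step 3 (diagonal sums).}
By \eqref{e:dg}, $|f(g_N)-\hat f(\sg)|\lesssim\omega W'+\tau W$. Permutation invariance, \eqref{e:v} and Lemma \ref{l:two} give
\begin{equation}\label{e:P1}
\E\frac1N\sum_jf(g_j)v_j=\E[f(g_N)v_N]=\E[\sg^2\hat f(\sg)X]+O(\cE).
\end{equation}
Dropping $\nu$ on the right costs $O_\prec(N^{-1/2}(\Psi+\hat V)W)$. This has expectation $o(1)\cE$, because $\Psi\ge N^{-1/3}$. The entry $h_{NN}$ then contributes zero, and \eqref{e:T} gives
\[
\E_h[\sg^2\hat f(\sg)X]=\frac1N\sum_j\widehat{T_1f}(\hat g_j)\hat v_j+\frac1{N^2}\sum_{j,k}\widehat{T_2f}(\hat g_j,\hat g_k)\hat G_{jk}+O_\prec(W/N).
\]
Removing the hats costs $O(q^{-1}\omega((\hat V+\Psi)W'+\Psi^2W))$, which has expectation $O(\cE/q)$. Hence
\begin{equation}\label{e:P2}
|\E[\sg^2\hat f(\sg)X]|\lesssim(\mathfrak P+\mathfrak O)/q+o(1)\cE .
\end{equation}
Together with \eqref{e:P1} and Step 2, this yields $\mathfrak P\lesssim\cE$. The right side of \eqref{e:P2} is therefore $o(1)\cE$. Taking $f$ proportional to $F$ proves both claims. \qed

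\section{Edge Statistics of $H$}\label{s:loop}

We use the following special case of a theorem of Bourgade and Huang, for the real symmetric class.

\begin{theorem}[{\cite[Theorem 1.12]{BH}}]\label{t:BH}
Let $\mu_N$ be random finite point configurations on $\mathbb R$. Let $Y(w)=c_N+\int(x-w)^{-1}d\mu_N(x)$, where $c_N$ is real and random, and assume that $Y(w)$ has finite moments of all orders. Suppose that for every $k\ge0$, uniformly for $w_0,\dots,w_k$ in compact subsets of $\mathbb C\setminus\mathbb R$,
\begin{equation}\label{e:loop}
\E\Big[\big(Y(w_0)^2-w_0+Y'(w_0)\big)\prod_{j=1}^kY(w_j)+2\sum_{j=1}^k\partial_{w_j}\frac{Y(w_0)-Y(w_j)}{w_0-w_j}\prod_{l\ne0,j}Y(w_l)\Big]\to0 .
\end{equation}
Then $\mu_N$ converges in distribution to the Airy$_1$ point process in the vague topology.
\end{theorem}

Let $Y^-$ be the function $Y$ built from $-H$. The matrix $-H$ satisfies Definition \ref{d:H} and has the same $\chi$, $g_j$ and $\cL$, so all previous results apply to it.

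\begin{proposition}\label{p:loop}
Let $\Phi$ be a smooth function of the values of $Y^-$ at finitely many fixed nonreal points, with values in $[1,2]$ and bounded derivatives. Then \eqref{e:loop} holds under the measure $\Phi\,d\bQ/\E\Phi$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
Theorem \ref{t:BH} and Proposition \ref{p:loop} show that $\sum_i\delta_{N^{2/3}(\lambda_i-\cL)}$ converges vaguely to the Airy$_1$ process under each measure $\Phi\,d\bQ/\E\Phi$. Proposition \ref{p:rig}(ii) prevents points from escaping to $+\infty$. Hence the $k$ largest points converge to $(\mathfrak a_i)_{i\le k}$. The same holds for $-H$.

By Proposition \ref{p:rig}(i), the functions $Y^-$ are tight for locally uniform convergence, since they map the upper half plane into itself. Take a subsequence along which $Y^-$ and the $k$ largest points converge jointly. The limit law of these points does not depend on $\Phi$, so they are independent of the limit of $Y^-$. Locally uniform convergence of $Y^-$ implies vague convergence of its point configuration. So the limit of $Y^-$ determines the limiting points at the left edge, and the two edges are independent.

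Proposition \ref{p:rho} replaces $\cL$ by $\rho(H)$, and we may pass from $\bQ$ to $\bP$.
\end{proof}

\subsection{Proof of Proposition \ref{p:loop}}

By conjugation we may assume $\Im w_0>0$. We use the notation of Section \ref{s:rig} at $z=\cL+N^{-2/3}w_0$, and write $\hat G_j=\hat G(\hat\cL+1/N+N^{-2/3}w_j)$. Let $\omega$ now be the sum of the variables $\omega$ over all spectral parameters involved, at both edges. Let $\cW$ be one plus the sum of the corresponding $|Y|$ and $|Y^-|$. Then $\Psi^2\lesssim N^{-2/3}\cW$, and $\cW$ has bounded moments by Proposition \ref{p:rig}. In particular $\cW\prec1$.

\noindent\textit{Step 1 (expansions).}
Here $\theta=1+o(1)$. By Propositions \ref{p:weak} and \ref{p:tree}(i), $\sg$ and $G^\circ_{NN}$ equal $-1+O(\beta)$, and $g_N'=1+O(\beta)$ near $\theta$. We have the exact identity
\[
m(\hat z)-\hat m=\frac1NG^\circ_{NN}(1+h^T\hat G^2h).
\]
With \eqref{e:dL} and \eqref{e:shift}, and arguing likewise at each $w_j$, it gives
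\begin{equation}\label{e:dY}
Y(w_j)-\hat Y(w_j)=-N^{-2/3}h^T\hat G_j^2h+O(N^{-1/3}\beta\omega\cW).
\end{equation}
Both sides are $O(N^{-1/3}\omega\cW)$. The same holds for $Y^-$. In particular $\cW$ is tame. By Cauchy's formula, $Y$, its derivatives and its difference quotients differ from their hatted versions by $O_\prec(N^{-1/3})$.

Now decompose
\[
v_N=(G_{NN}-G^\circ_{NN})+(G^\circ_{NN}-\sg)+(\sg-g_N(\hat\theta))+(g_N(\hat\theta)-g_N(\theta)).
\]
The first term is $O(\beta\omega\Psi^2)$ by \eqref{e:shift}. The second is $\sg^2X+\sg^2G^\circ_{NN}X^2$ by \eqref{e:v}. The third is at most $\tau$. The fourth is $-(1+O(\beta))(\theta-\hat\theta)$, which is evaluated by the identity above. Thus
\begin{equation}\label{e:fine}
v_N=\sg^2X-Z^2+\frac1Nh^T\hat G^2h+O\big(\beta|Z|^2+|U||Z|+|U|^2+\beta\omega\Psi^2+\tau\big).
\end{equation}
By Lemma \ref{l:two}, the error times any fixed power of $\cW$ has expectation $o(N^{-2/3})$. By \eqref{e:v} and the same lemma,
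\begin{equation}\label{e:vZ}
v_N=Z+o_2(\Psi),\qquad \beta v_N=o_2(\Psi).
\end{equation}

Let $F=\Phi\prod_{j=1}^kY(w_j)$ and $F_j=\Phi\prod_{l\ne0,j}Y(w_l)$. Since $N^{1/3}(\theta-\theta_*)=Y(w_0)+N^{-1/3}w_0$, we have $N^{2/3}P=Y(w_0)^2-w_0+o(1)\cW^2$. Therefore
\begin{equation}\label{e:split}
\E[(Y(w_0)^2-w_0)F]=N^{2/3}\E[v_N\hat F]+N^{2/3}\E[v_N(F-\hat F)]+o(1).
\end{equation}

Below we drop the density $\nu$ in the terms $Z^2$, $N^{-1}h^T\hat G^2h$ and $N^{-2/3}Zh^T\hat G_j^2h$. This costs $O_\prec(N^{-5/6})$ by \eqref{e:nu}. Indeed, $|Z|\le1$ with overwhelming $\bP_h$-probability by Lemma \ref{l:lde}. Also $\E_h|Z|^2\prec N^{-2/3}$, and $\E_h|h^T\hat G_j^2h|^2\prec N^{2/3}$ by the Ward identity and \eqref{e:quad}.

\noindent\textit{Step 2 (the first term of \eqref{e:split}).}
Proposition \ref{p:key} applies with $W=\cW^k$ and $W'=N^{-1/3}\cW^{k+1}$, and then $\cE\lesssim N^{-2/3}$. So $\E[\sg^2X\hat F]=o(N^{-2/3})$. Moreover,
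\[
\E_hZ^2=\frac2{N^2}\Tr\hat G^2+O(1/N),\qquad \frac1N\E_h[h^T\hat G^2h]=\frac1{N^2}\Tr\hat G^2=N^{-2/3}\hat Y'(w_0).
\]
By \eqref{e:fine}, the first term of \eqref{e:split} is $-\E[Y'(w_0)F]+o(1)$.

\noindent\textit{Step 3 (the second term of \eqref{e:split}).}
Expand $F-\hat F$ to first order in the increments of $Y$ and $Y^-$. The remainder is $O_\prec(N^{-2/3})$, which is negligible after multiplication by $v_N$. By \eqref{e:dY}, \eqref{e:vZ} and $\omega=O_2(1)$, the increment of $Y(w_j)$ contributes
\[
-\E\big[\hat F_j\,\E_h[Z\,h^T\hat G_j^2h]\big]+o(1).
\]
Direct integration and the resolvent identity give
\[
\E_h[Z\,h^T\hat G_j^2h]=\frac2{N^2}\sum_{a\ne c}\hat G_{ac}(\hat G_j^2)_{ac}=2\partial_{w_j}\frac{\hat Y(w_0)-\hat Y(w_j)}{w_0-w_j}+O_\prec(N^{-2/3}).
\]
The error accounts for the diagonal terms.

The increments of $Y^-$ and their conjugates lead to the same formula, with $\hat G_j$ replaced by a Green's function $\hat G^-$ of $-\hat H$ near its right edge. Every eigenvalue is at distance at least $1$ from one of the two edges. So $|\Tr\hat G(\hat G^-)^2|\lesssim N/\eta+\Tr|\hat G^-|^2\prec N^{5/3}$, and these terms contribute $o(1)$.

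Removing the hats and inserting both steps into \eqref{e:split} proves the proposition. \qed

\section{Adjacency Matrices}\label{s:graph}

Let $\be=N^{-1/2}(1,\dots,1)^T$, and let $u_i$ be the normalized eigenvectors of $H$. To restore the mean of $A$ we need the following estimate.

\begin{proposition}\label{p:iso}
For fixed $i$, $N^{2/3}(\langle\be,u_i\rangle^2+\langle\be,u_{N+1-i}\rangle^2)\to0$ in probability.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:graph}]
We have $(A+pI)/\sqrt{d(1-p)}=H+f\be\be^T$ with $f\ge\sqrt d$. Denote the eigenvalues of this matrix by $\lambda_i'$. By interlacing, $\lambda'_{k+1}\le\lambda_k$ and $\lambda'_{N+1-k}\ge\lambda_{N+1-k}$. We work on the event $\|H\|\le K$.

Let $\mathcal U$ be the span of $u_1,\dots,u_k$, and let $\pi^2$ be the squared norm of the projection of $\be$ on $\mathcal U$. By Proposition \ref{p:iso}, $N^{2/3}\pi^2\to0$ in probability. Let $\be_\perp$ be the normalized projection of $\be$ on $\mathcal U^\perp$. For $x=u+t\be_\perp$ with $u\in\mathcal U$, and $\pi^2\le1/2$, we have $t^2\le4\langle\be,x\rangle^2+4\pi^2\|x\|^2$. Hence, once $f\ge8K$,
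\[
\langle x,(H+f\be\be^T-\lambda_k)x\rangle\ge-2Kt^2+f\langle\be,x\rangle^2\ge-8K\pi^2\|x\|^2 .
\]
The min-max principle gives $\lambda'_{k+1}\ge\lambda_k-8K\pi^2$.

At the left edge, let $\mathcal U$ be the span of the last $k$ eigenvectors. Test on the $k$-dimensional space of vectors $x=u+t\be_\perp$ orthogonal to $\be$. This gives $\lambda'_{N+1-k}\le\lambda_{N+1-k}+8K\pi^2$. Now (i) follows from Theorem \ref{t:main}.

For (ii), let $H'$ be $A/\sqrt d$ with independent random signs on the edges. It satisfies Definition \ref{d:H}, and $\rho(H')=\rho(A)/\sqrt d$. The squared entries obey
\[
(1-p)s'_{ij}\le s_{ij}\le s'_{ij}+2p/N .
\]
The first inequality gives $\rho(H)\ge\sqrt{1-p}\,\rho(H')$. Take the numbers $y_{ji}\le M$ constructed for $H'$ in the proof of Proposition \ref{p:rho}. By the second inequality they satisfy \eqref{e:schur} for $H$ with $\lambda=\rho(H')+2Mp$. So $\rho(H)=\rho(A)/\sqrt d+O(p)$ with probability $1-o(1)$. Since $p=o(N^{-2/3})$, (ii) follows from (i).
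\end{proof}

\subsection{Proof of Proposition \ref{p:iso}}

By symmetry we consider only $u_i$. Take $z=\cL+\ri N^{-2/3}$. Then
\[
\Im\langle\be,G\be\rangle\ge\frac{N^{2/3}\langle\be,u_i\rangle^2}{1+N^{4/3}(\lambda_i-\cL)^2}.
\]
The denominator is tight by Theorem \ref{t:main} and Proposition \ref{p:rho}. So it suffices to prove $\E\Im\langle\be,G\be\rangle\to0$.

Let $y_j=\frac1N\sum_kG_{jk}$, and define $y_j^\circ$ and $\hat y_j$ likewise. Put $\Upsilon^2=\frac1N\sum|y_j|^2$ and $\upsilon^2=\E\Upsilon^2=\E|y_N|^2$. The Ward identity gives
\begin{equation}\label{e:ups}
N^{1/3}\upsilon^2=\Im\E y_N=\frac1N\E\Im\langle\be,G\be\rangle .
\end{equation}
Set $\cE_1=N^{-1}+N^{-1/3}\upsilon$. By Proposition \ref{p:rig}, all moments of $N^{1/3}\Psi$ are bounded.

The resolvent identity and Cauchy--Schwarz give $|y_j-y_j^\circ|\lesssim\beta\Upsilon(\Im G_{jj}/(N\eta))^{1/2}$. In particular $\E|y_N-y_N^\circ|=o(1)\cE_1$, by Lemma \ref{l:two}. Since $y_j^\circ-\hat y_j=G^\circ_{jN}y_N^\circ/G^\circ_{NN}$, we also have
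\begin{equation}\label{e:dy}
\Big(\frac1N\sum_{j<N}|y_j-\hat y_j|^2\Big)^{1/2}\lesssim\omega^{1/2}\Psi(|y_N|+\Upsilon).
\end{equation}
So $J=\sum_jh_j\hat y_j$ satisfies $\E|J|^2\lesssim\E\hat\Upsilon^2+N^{-10}\lesssim\upsilon^2+N^{-10}$. By the Schur complement formula and \eqref{e:v},
\begin{equation}\label{e:y}
y_N^\circ=G^\circ_{NN}\Big(\frac1N-J\Big)=\frac{G^\circ_{NN}}N-\sg J-\sg G^\circ_{NN}XJ .
\end{equation}

We now repeat the contraction of Section \ref{s:key} with $W=1$ and $W'=\Psi^2$. Let
\[
\mathfrak Y=\sup_f\Big|\E\frac1N\sum_jf(g_j)y_j\Big|,
\]
over admissible $f$ of one variable. Permutation invariance, \eqref{e:dg}, \eqref{e:y} and Lemma \ref{l:two} show that the expectation equals $-\E[\sg\hat f(\sg)J]+O(\cE_1)$. By \eqref{e:nu} and the last identity in \eqref{e:T},
\[
\E[\sg\hat f(\sg)J]=\E\frac1N\sum_j\widehat{T_3f}(\hat g_j)\hat y_j+o(1)\cE_1=O\big((\mathfrak Y+\cE_1)/q\big)+o(1)\cE_1 .
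\]
Here the hats were removed using \eqref{e:dy}, Cauchy--Schwarz and $\frac1N\sum|g_j-\hat g_j|^2\lesssim\omega\Psi^2$. Hence $\mathfrak Y\lesssim\cE_1$. Taking $f=1$ then gives $\E[\sg J]=o(1)\cE_1$.

For the last term of \eqref{e:y}, Lemma \ref{l:two} gives $\sg G^\circ_{NN}X=Z+o_2(\Psi)$. We have $\E_h[ZJ]=0$, because every monomial in $ZJ$ contains some entry to the first power. By \eqref{e:nu} and Lemma \ref{l:lde}, $\E[ZJ]=o(1)\cE_1$. Finally, $\Im G^\circ_{NN}=o(1)$ by \eqref{e:weak}.

Thus \eqref{e:ups} and \eqref{e:y} yield
\[
N^{1/3}\upsilon^2=o(1)\big(N^{-1}+N^{-1/3}\upsilon\big).
\]
It follows that $\upsilon=o(N^{-2/3})$. By \eqref{e:ups}, $\E\Im\langle\be,G\be\rangle=N^{4/3}\upsilon^2\to0$. \qed

\end{document}
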